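\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\W}{\mathcal W}
\newcommand{\dW}{\delta\mathcal W}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\title{Collapse, Creation of Handles and Non-Uniqueness\\ for the Willmore Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the energy inequality does not select a unique solution of the Willmore flow. In every genus $g\ge1$ there is a smooth embedded surface of energy below $8\pi$ whose flow loses all its handles in finite time, and which can then be continued, with decreasing energy, both as a sphere and as a surface of genus $g$. Handles can also grow out of smooth surfaces: every triaxial ellipsoid is the initial trace of a smooth Willmore flow of each genus.
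\end{abstract}

{\small\setcounter{tocdepth}{1}\tableofcontents}

\section{Introduction}

This paper studies changes of topology along the Willmore flow and their consequences for uniqueness. We first fix the notation.

\paragraph{Willmore Surfaces.}
Unless it is called immersed, a \emph{surface} is the smooth connected boundary $S=\partial\Omega$ of a bounded domain in $\R^3$. We write $\nu$ for its outer normal, $\sigma$ for its area measure, $A$ for its second fundamental form, $H=\frac12\operatorname{tr}A$ and $\vec H=H\nu$. The Willmore energy, its $L^2$-gradient and the norm of the latter are
\[
\W(S)=\int_SH^2\,d\sigma,\qquad \dW=\Delta H+|A^\circ|^2H,\qquad w(S)=\|\dW\|_{L^2(S)}.
\]
The energy is M\"obius invariant. The minimal surfaces $\xi_{g,1}\subset S^3$ of \textsc{Lawson} \cite{La} project to critical points of genus $g\geq1$, whose energy we call $\omega_g$. One has $\omega_1=2\pi^2$, and $\omega_g<8\pi$ for all $g$ by \textsc{Kusner} \cite{Ku}.

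\paragraph{Willmore Flows.}
A \emph{Willmore flow} is a family of closed immersed surfaces with normal velocity $-\dW$. Along it, $\frac d{dt}\W=-w^2$.

\textsc{Kuwert} and \textsc{Sch\"atzle} \cite{KS1,KS2,KS3} proved that spheres of energy below $8\pi$ flow for all time and become round. \textsc{Dall'Acqua}, \textsc{M\"uller}, \textsc{Sch\"atzle} and \textsc{Spener} \cite{DMSS} obtained the same threshold for tori of revolution, and gave reasons why $8\pi$ could be the threshold in any genus. Convergence also holds near a fixed local minimizer, by \textsc{Chill}, \textsc{Fa\v sangov\'a} and \textsc{Sch\"atzle} \cite{CFS}; see also \cite{MN}. The singular examples of \textsc{Blatt} \cite{Bl} and of \cite{DMSS} have energy above $8\pi$, and those works leave open whether the singular time is finite. For numerical evidence see \cite{MS}, and for a recent survey see \cite{LMR}.

\paragraph{Energy-Decreasing Flows.}
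Once singularities occur, one asks which condition selects a continuation. For the harmonic map flow of surfaces, \textsc{Freire} \cite{Fr} proved uniqueness of weak solutions with non-increasing energy. Without that condition uniqueness fails, because bubbles can be created; this is due to \textsc{Topping} \cite{To} and to \textsc{Bertsch}, \textsc{Dal Passo} and \textsc{van der Hout} \cite{BDH}. A bubble is reinserted at the blow-up time itself by \textsc{D\'avila}, \textsc{del Pino} and \textsc{Wei} \cite{DPW}.

For the Willmore flow, \textsc{Palmurella} and \textsc{Rivi\`ere} \cite{PR} introduced a class of weak solutions in which the energy is controlled at almost every time. They proved uniqueness for smooth spheres of small energy, where no singularity forms. To our knowledge, neither creation of bubbles nor non-uniqueness was known at larger energy. We find both among solutions that are smooth at all times but one.

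\begin{definition}\label{def:flow}
Let $I\subset(0,T')$ be finite. A family of surfaces $S(t)=\partial\Omega(t)$, $t\in[0,T')\setminus I$, is an \emph{energy-decreasing Willmore flow} if:
\begin{enumerate}
\item[(i)] it is a smooth Willmore flow on each component of $[0,T')\setminus I$;
\item[(ii)] the area measures $\sigma_t$ and the functions $1_{\Omega(t)}$ extend continuously across $I$, weakly and in $L^1$ respectively;
\item[(iii)] $\W(S(t))+\int_s^tw^2\le\W(S(s))$ for all $s<t$ outside $I$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:main}
Let $g\ge1$ and $\eta>0$. There are a surface $S_0$ of genus $g$ with $\W(S_0)<\min\{\omega_g+\eta,8\pi\}$ and times $0<T<T'<\infty$ such that:
\begin{enumerate}
\item[(i)] the smooth Willmore flow starting from $S_0$ has maximal time $T$;
\item[(ii)] two energy-decreasing Willmore flows on $[0,T')$, with $I=\{T\}$, start from $S_0$. For $t>T$, one consists of spheres and the other of surfaces of genus $g$.
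\end{enumerate}
\end{theorem}

By (i), global existence below $8\pi$ holds in genus zero and in no other genus. The second continuation in (ii) comes from a phenomenon that also occurs for smooth data. We call a surface \emph{symmetric} if it is invariant under $x_1\mapsto-x_1$ and under $x_2\mapsto-x_2$, and we call $\R e_3$ \emph{the axis}.

\begin{theorem}\label{thm:birth}
Let $\Sigma$ be a symmetric surface, let $p\in\Sigma$ be a non-umbilic point on the axis, and let $g\ge1$. There is a smooth Willmore flow $S(t)$, $0<t<t_0$, of closed immersed surfaces of genus $\operatorname{genus}(\Sigma)+g$, with
\[
\W(S(t))\le\W(\Sigma)+\omega_g-4\pi,
\]
which converges to $\Sigma$ as $t\downarrow0$ in the sense of measures, and smoothly away from $p$.
\end{theorem}

\paragraph{Conservation Laws on a Time Slice.}
The idea we take from \cite{PR} is to fix the time and the M\"obius gauge, to read the flow as an elliptic equation with a source in $L^2$, and to use the conservation laws of \textsc{Rivi\`ere} \cite{Ri} and \textsc{Bernard} \cite{Be} with that source kept in them.

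We apply it to a nearly round sphere which carries a small inverted Lawson surface at its south pole. With $\vartheta$ the angle around the axis, the laws for translations, dilations and inversions give
\begin{equation}\label{eq:key}
\int_S\Theta\,\dW\,d\sigma=o(w),\qquad \Theta=(1-x_3)\cos2\vartheta,
\end{equation}
however small the handles are. So $\int_\Omega\Theta$ is almost conserved along the flow, although without handles it would decay. The handles have to make up the difference. For one sign this would require them to have negative size, and they collapse. For the other sign they grow.

Conservation laws are a known obstruction to bubbling for exact Willmore surfaces; see for instance \cite{Ma}. The growth is started by the energy gain that \textsc{Bauer} and \textsc{Kuwert} \cite{BK} found for connected sums.

\paragraph{Final Comments.}
Condition (iii) is the global energy inequality at almost every time. In our second continuation the handles vanish near one pole and reappear near the other. We therefore make no claim about uniqueness under a \emph{local} energy inequality, or under a comparison with the energy of the limit surface at the instant $T$. We also do not claim that the singularities persist under non-symmetric perturbations.

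\section{Preliminaries}

We write $X=(x,x_3)$ with $x=|x|(\cos\vartheta,\sin\vartheta)$. Balls in $\R^3$ are denoted by $B_r(X)$ and centred discs in $\R^2$ by $D_r$, with $B=B_1(0)$ and $D=D_1$. The genus $g\geq1$ is fixed, and constants may depend on it.

\begin{theorem}[\cite{LY}, \cite{Si}, {\cite[Appendix]{KS3}}]\label{thm:Simon}
Let $S$ be a closed connected immersed surface. If $\W<8\pi$, it is embedded. One has $(\operatorname{diam}S)^2\le C\sigma(S)\W$ and $\sigma(B_r(X))\le C\W r^2$. If $S$ lies in a ball of radius $R$, then $\sigma(S)\le R^2\W$. For $0<r\le R$ and $0<\gamma\le1$,
\begin{equation}\label{eq:mono}
r^{-2}\sigma(B_r(X))\le(1+\gamma)R^{-2}\sigma(B_R(X))+\frac C\gamma\int_{B_R(X)}H^2\,d\sigma .
\end{equation}
This also holds for integral varifolds with $\vec H\in L^2$, which therefore have a density at every point.
\end{theorem}

We note two consequences. First, the tangent cones of such a varifold are stationary and integral. By the regularity theorem of \textsc{Allard} \cite{Al}, no density lies in $(1,1+\gamma_0)$, where $\gamma_0>0$ is universal. Second, if $\W(S)\le8\pi$ and $d$ is the distance to a closed set, then
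\begin{equation}\label{eq:spike}
\inf_Sd\le\varepsilon/2\ \text{ and }\ \sup_Sd\ge\varepsilon\quad\Longrightarrow\quad\int_Sd\,d\sigma\ge c\varepsilon^3 .
\end{equation}
Indeed, $\{d\ge\varepsilon/2\}$ contains $N$ disjoint balls of radius $\varepsilon/4N$ centred on $S$. One of them has $\int H^2\le8\pi/N$. For a large fixed $N$, \eqref{eq:mono} with $r\to0$ bounds its area from below.

\begin{theorem}[\cite{KS1,KS2}]\label{thm:KS}
There are $\varepsilon_0,c>0$ such that the following hold for closed immersed surfaces and $\varepsilon\le\varepsilon_0$.
\begin{enumerate}
\item[(i)] If $\int_{B_{2r}}|A|^2\le\varepsilon$, then $\|A\|^2_{L^\infty(B_r)}\le C\sqrt\varepsilon\,(\|\dW\|_{L^2(B_{2r})}+r^{-2}\sqrt\varepsilon)$.
\item[(ii)] If $\int_{B_r(X)}|A|^2\le\varepsilon$ for all $X$, the flow exists on $[0,cr^4]$ and satisfies there the same bound with $C\varepsilon$.
\item[(iii)] If a flow satisfies $\int_{B_{2r}}|A|^2\le\varepsilon$ on $[0,T]$ with $T\le r^4$, then
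\begin{gather*}
\|\nabla^jA\|_{L^2(B_r)}+t^{1/4}\|\nabla^jA\|_{L^\infty(B_r)}\le C_j\sqrt\varepsilon\,t^{-j/4},\\
\int_{\overline B_r}|A|^2\,d\sigma_t\le\int_{B_{2r}}|A|^2\,d\sigma_0+C\varepsilon t/r^4 .
\end{gather*}
Moreover $\|\nabla^jA\|_{L^\infty(B_r)}$ is bounded on $[0,T]$ in terms of $r$ and the initial norms $\|\nabla^iA\|_{L^2(B_{2r})}$, $i\le j+2$.
\end{enumerate}
\end{theorem}

We call $X$ \emph{$r$-regular} if $\int_{B_r(X)}|A|^2\le\varepsilon_1$. The universal constant $\varepsilon_1$ is so small that $\int_{B_{2r}}|A|^2\le\varepsilon_0$ whenever all points of $B_{2r}$ are $r$-regular.

\begin{theorem}[\cite{DM}]\label{thm:DM}
A surface of area $4\pi$, suitably oriented, satisfies $\|A-\mathrm{Id}\|_{L^2}\le C\|A^\circ\|_{L^2}$.
\end{theorem}

\begin{theorem}[\cite{Ri,Be,PR,BK}]\label{thm:conf}
For a M\"obius map $h$ one has $\dW_{h(S)}\circ h=|Dh|^{-3}\dW_S$, with corresponding normals. On a closed surface,
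\begin{equation}\label{eq:Noether}
\int_S\dW\,\langle Z,\nu\rangle\,d\sigma=0\qquad\text{for }Z=e_3,\quad Z=X,\quad Z=|X|^2e_3-2x_3X .
\end{equation}
Consider an inversion with centre $X_0$, and put $\tilde X=X-X_0$. It preserves $|A^\circ|^2d\sigma$ and $|\tilde X|^{-2}d\sigma$, and it pulls $H^2d\sigma$ back to $\big|\vec H+2\tilde X^\perp/|\tilde X|^2\big|^2d\sigma$. If $X_0$ lies on the surface $S$, the image has energy $\W(S)-4\pi$.
\end{theorem}

For a family with normal velocity $V$, a bounded Borel function $f$ and a smooth function $\zeta$,
\begin{equation}\label{eq:transport}
\frac d{dt}\int_\Omega f\,dX=\int_SfV\,d\sigma,\qquad\frac d{dt}\int_S\zeta\,d\sigma=\int_S(\partial_\nu\zeta-2H\zeta)V\,d\sigma ,
\end{equation}
the first in integrated form. Thus, under bounds on area and energy, $1_\Omega$ in $L^1$ and $\int\zeta\,d\sigma$ for bounded Lipschitz $\zeta$ change by at most $C\int\|V\|_{L^2}\,dt$.

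Along the Willmore flow, let $\mathsf e=H^2$ or $\mathsf e=\frac14|A|^2$, and let $\zeta=\zeta(X,t)$. The first variation formulas and two integrations by parts give
\begin{equation}\label{eq:local}
\Big|\frac d{dt}\int\zeta\mathsf e+\int\zeta\,\dW^2\Big|\le C\int\Big(|\partial_t\zeta||A|^2+|\dW|\big(|D\zeta|(|\nabla A|+|A|^2)+|D^2\zeta||A|\big)\Big).
\end{equation}

The following facts on Lawson's surfaces are proved in Appendix \ref{app}. Part (ii) is due to \textsc{Weiner} \cite{We} for $g=1$ and to \textsc{Kusner} and \textsc{Wang} \cite{KuW} in general.

\begin{proposition}\label{prop:Lawson}
There is a symmetric M\"obius image $M\subset\R^3$ of $\xi_{g,1}$ such that:
\begin{enumerate}
\item[(i)] near $0$, $M$ is the graph of $u_M=P+O(|x|^4)$, with the enclosed domain below it, where
\[
P=Q+\beta|x|^2,\qquad Q=x_1^2-x_2^2,\qquad\beta\in\R;
\]
\item[(ii)] the second variation of $\W$ at $M$ is non-negative, and its kernel consists of the normal parts of conformal Killing fields.
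\end{enumerate}
\end{proposition}

\section{Consequences of the Stability of Lawson's Surfaces}

The fields in \eqref{eq:Noether} span the symmetric conformal Killing fields. They generate a group $\cH\cong PSL_2(\R)$, which consists of the maps $X\mapsto aX+be_3$ and
\[
h_{a,b,z}(X)=be_3+a\,\frac{(x,\,z-x_3)}{|X-ze_3|^2},\qquad a>0,\quad b,z\in\R .
\]
Let $M_\varphi$ denote the normal graph of $\varphi$ over $M$. The choice of gauge in the next lemma follows \cite{MN,PR}.

\begin{lemma}\label{lem:coercive}
If $\varphi$ is smooth, symmetric and small in $C^1$, there is $h\in\cH$ within $C\|\varphi\|_{C^1}$ of the identity such that $h(M_\varphi)=M_\psi$ and $\|\psi\|^2_{W^{2,2}}\le C(\W(M_\varphi)-\omega_g)$.
\end{lemma}

\begin{proof}
By the implicit function theorem we can make $\psi$ orthogonal to the normal parts of the three fields, with $\|\psi\|_{C^1}\le C\|\varphi\|_{C^1}$. Being symmetric, $\psi$ is then orthogonal to the whole kernel. By G\aa rding's inequality, the second variation at $\psi$ is at least $c\|\psi\|_{W^{2,2}}^2$. The integrand of $\W(M_\psi)$ is a polynomial of degree two in $\nabla^2\psi$, with coefficients smooth in $(\psi,\nabla\psi)$. So the Taylor remainder is at most $C\|\psi\|_{C^1}\|\psi\|_{W^{2,2}}^2$.
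\end{proof}

Fix $z_0>0$ such that $0$ is the only point of $M$ on the axis with $|x_3|\le2z_0$. Then fix a small $\gamma>0$, and after it a much smaller $\ell>0$. Both depend only on $M$.

\begin{definition}
$\cN$ is the set of symmetric surfaces with $\W<8\pi$, at Hausdorff distance at most $\gamma\ell$ from $M$, such that
\[
\int_{B_\ell(X)}|A|^2\,d\sigma\le\gamma^2,\qquad\sigma(B_\ell(X))\le(1+\gamma)\pi\ell^2\qquad\text{for all }X.
\]
\end{definition}

By \eqref{eq:mono}, surfaces in $\cN$ satisfy, with a universal $C$,
\begin{equation}\label{eq:ratio}
\sigma(B_r(X))\le(1+C\gamma)\pi r^2\qquad\text{for }r\le\ell .
\end{equation}

\begin{lemma}\label{lem:N}
\begin{enumerate}
\item[(i)] Every $S\in\cN$ has $\W(S)\ge\omega_g$. Moreover, for all $X_0$ and all small $r$,
\[
\int_{S\setminus B_r(X_0)}H^2\,d\sigma\ge\omega_g-C|\log r|^{-1/2}.
\]
\item[(ii)] Let $S_k\in\cN$ with $\W(S_k)\to\omega_g$. Along a subsequence there are $h_k\in\cH$, within $C_M\gamma$ of the identity, such that $h_k(S_k)\to M$ in Hausdorff distance and as measures, and
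\begin{equation}\label{eq:noconc}
\limsup_{k\to\infty}\ \sup_X\int_{h_k(S_k)\cap B_r(X)}|A|^2\,d\sigma\le C_Mr^2\qquad\text{for every }r>0 .
\end{equation}
The constant $C_M$ does not depend on $\gamma$ or $\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: smoothing.} Let $S^t$, $0\le t\le\tau=c\ell^4$, be the flow of $S\in\cN$. It is symmetric by uniqueness, and it is embedded. Theorem \ref{thm:KS} gives $|\nabla^jA|\le C_j\gamma t^{-(j+1)/4}$. With constants depending on $\ell$, it also gives\begin{equation}\label{eq:smoothing}
\|A\|_{L^2}\le C,\qquad\|\nabla A\|_{L^2}+\|A\|_{L^4}^2\le Ct^{-1/4},\qquad\|A\|_{L^\infty}^2\le C(1+w).
\end{equation}
The speed is at most $C\gamma t^{-3/4}$. Along a geodesic of $S^\tau$, the signed distance to $M$ is therefore bounded by $C\gamma\ell$, and its second derivative by $C\gamma/\ell$. So its first derivative is bounded by $C\gamma$. These constants depend only on $M$.

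Hence $S^\tau$ covers $M$ under the nearest point projection. The sheets are ordered by height and $S^\tau$ is connected, so there is only one. Thus $S^\tau=M_\varphi$ with $\|\varphi\|_{C^1}\le C\gamma$, and $\W(S)\ge\W(S^\tau)\ge\omega_g$ by Lemma \ref{lem:coercive}.

\emph{Step 2: removing a ball.} Put $s=(|X-X_0|^4+t)^{1/4}$ and $L=\log(\tau^{1/4}/r)\geq1$. Let $\zeta\in[0,1]$ be a smooth function of $\log s$ which vanishes for $s\le r$ and equals $1$ for $s\ge\tau^{1/4}$, with
\[
s|D\zeta|+s^2|D^2\zeta|+s^4|\partial_t\zeta|\le C/L .
\]
We integrate \eqref{eq:local} with $\mathsf e=H^2$ over $(0,\tau)$, and use $\int w^2\le8\pi$. By \eqref{eq:smoothing} and the area bound, the first term on the right contributes at most
\[
\frac CL\int_0^\tau(1+w)(t+r^4)^{-1/2}\,dt\le CL^{-1/2}.
\]
On each of the $O(L)$ space-time regions $R\le s\le2R$, the integral of $s^{-2}(|\nabla A|^2+|A|^4)+s^{-4}|A|^2$ is bounded, again by \eqref{eq:smoothing}. By Cauchy--Schwarz the remaining terms also contribute $O(L^{-1/2})$. Since $\zeta\equiv1$ at $t=\tau$, and $\zeta=0$ on $B_r(X_0)$ at $t=0$, this proves (i).

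\emph{Step 3: compactness.} In (ii), Step 1 gives $\int_0^\tau w(S_k^t)^2\,dt\to0$. Lemma \ref{lem:coercive} and the curvature bounds give $h_k$ with $h_k(S_k^\tau)\to M$ smoothly. We may assume $h_k\to h$.

For $t\ge t_1>0$ the surfaces have bounded geometry, so $\|\dW\|_{L^\infty}^2\le C(t_1)w$ by interpolation. Before time $t_1$, points move by at most $Ct_1^{1/4}$. Hence the Hausdorff distance between $S_k$ and $S_k^\tau$ tends to zero.

By \eqref{eq:transport}, \eqref{eq:local} and \eqref{eq:smoothing}, the measures $\sigma$ and $|A|^2\sigma$ of $S_k$ have the same limits as those of $S_k^\tau$, namely the corresponding measures of $h^{-1}(M)$. Applying $h_k$ changes $|A|^2\sigma$ into a measure bounded by $C(1+|A|^2)\sigma$, which gives \eqref{eq:noconc}.
\end{proof}

We now describe spheres carrying small handles. Set
\[
\mathfrak d(S)=(\W(S)-\omega_g)_++|\Omega\triangle B| .
\]

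\begin{definition}
A surface $S$ with $\sigma(S)\le200$ and $\mathfrak d(S)\le1$ is \emph{admissible} if $S=h_{a,b,z}(\hat S)$, where $\hat S\in\cN$, $|z|\le z_0$, and $ze_3$ lies in the unbounded component of $\R^3\setminus\hat S$.
\end{definition}

The number $a$ measures the size of the handles. With $d=|X-ze_3|$ we have $|Dh_{a,b,z}|=a/d^2$, so Theorem \ref{thm:conf} gives
\begin{equation}\label{eq:weight}
\|d^4\dW\|_{L^2(\hat S)}=a^2w(S).
\end{equation}

\begin{lemma}\label{lem:adm}
For any representation of an admissible surface, $S\subset B_C(0)$, $|b|\le C$ and $C^{-1}a\le\dist(ze_3,\hat S)\le Ca$. There is $c_1>0$ such that $S$ misses $B_{c_1a}(be_3)$ and
\begin{equation}\label{eq:offpole}
\int_{S\cap B_r(X)}|A|^2\,d\sigma\le3\gamma^2\qquad\text{whenever }r\le c_1|X-be_3| .
\end{equation}
\end{lemma}

\begin{proof}
Write $h=h_{a,b,z}$. Then $|h(X)-be_3|=a/d(X)$ and $|h(X)-h(X')|=a|X-X'|/(d(X)d(X'))$. The diameters of $S$ and $\hat S$ are bounded above and below, $\Omega$ meets $B$, and $d$ is bounded on $\hat S$. All claims before \eqref{eq:offpole} follow.

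If the ball in \eqref{eq:offpole} meets $S$, then $a\le C|X-be_3|$, so its preimage has diameter at most $Cc_1<\ell$. By Theorems \ref{thm:conf} and \ref{thm:Simon}, the integral is at most $2\gamma^2+Cc_1^2$.
\end{proof}

In particular curvature can concentrate only on the axis, and all points are $ca$-regular.

\begin{lemma}\label{lem:improve}
Let $S_k$ be admissible with $\mathfrak d(S_k)\to0$. A subsequence has representations in which $z_k\to0$ and $\hat S_k\to M$ in the sense of Lemma \ref{lem:N}(ii).
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:N}(ii) and absorb $h_k$ in the representation. The new point $z_ke_3$ is still exterior, and $|z_k|\le2z_0$. Suppose that $z_k\to z\ne0$. Then $ze_3\notin M$. Since the diameters of $S_k$ are bounded above and below, a subsequence of $S_k$ converges in Hausdorff distance to a M\"obius image of $M$. This image contains $S^2$, because $|\Omega_k\triangle B|\to0$. That is impossible for a connected surface of positive genus.
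\end{proof}

\begin{proposition}\label{prop:trap}
There is $\delta_0>0$ with the following property. If a smooth family of symmetric surfaces satisfies $\sigma(S(t))\le200$ and $\mathfrak d(S(t))\le\delta_0$, and $S(0)$ is admissible, then every $S(t)$ is admissible.
\end{proposition}

\begin{proof}
Let $\delta_0<\min\{1,8\pi-\omega_g\}$ be small. By Lemma \ref{lem:improve} and $\ell\ll\gamma$, every admissible $S(t)$ has a representation in which the conditions on $z$ and $\hat S$ hold strictly, even on slightly larger balls. So the set of admissible times is open.

Let $t_j\to t$ and $S(t_j)=h_j(\hat S_j)$. Suppose that $h_j$ leaves every compact subset of $\cH$. Up to isometries of $S^3$, the maps $h_j^{-1}$ are then dilations with diverging factors. As $S(t_j)$ converges smoothly, $\hat S_j$ subconverges in Hausdorff distance to a point or a round sphere. This is incompatible with $\hat S_j\in\cN$. So $h_j$ subconverges and $S(t)$ is admissible.
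\end{proof}

\section{Estimates on a Time Slice}

Let $f=f_0(x_3)\cos2\vartheta$ on $S^2$, with $f_0$ a polynomial. We extend $f$ homogeneously with degree zero and define the \emph{moment}
\[
m_f(S)=\int_\Omega f\,dX .
\]
We use $\Theta$ from \eqref{eq:key} and the orthonormal spherical harmonics $Y_l$, $l\ge2$, of this form. Their signs are chosen so that $\Theta=\sum_l\alpha_lY_l$ in $L^2(S^2)$ with $\alpha_l\ge0$. Then $Y_2$ is a positive multiple of $(1-x_3^2)\cos2\vartheta$, and $\alpha_2>0$. The linearization of $\dW$ at $S^2$ is $\frac12\Delta(\Delta+2)$. We call $\mu_l>0$ its eigenvalue on $Y_l$.

The goal of this section is the following theorem.

\begin{theorem}\label{thm:static}
For $\eta>0$ and $N\ge2$ there is $\delta>0$ such that every admissible $S$ with $\mathfrak d(S)\le\delta$ and $w=w(S)\le\delta$ satisfies
\begin{gather}
\Big|\int_S\Theta\,\dW\,d\sigma\Big|\le\eta w,\label{eq:staticA}\\
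\int_SY_l\,\dW\,d\sigma\le\mu_l\,m_{Y_l}(S)+\eta w\qquad\text{if }l\le N\text{ and }\alpha_l>0.\label{eq:staticB}
\end{gather}
\end{theorem}

No relation between $w$ and the size of the handles is assumed. As in \cite{PR}, we split off the part of the surface which carries the source. Here this part is an exact solution of the nonlinear equation, so that the error terms can be divided by the size of the handles.

\subsection{Graphs}

The energy of the graph of $u$ is $\int\cL(\nabla u,\nabla^2u)\,dx$. The function $\cL(p,q)$ is quadratic in $q$, smooth and even in $p$, and $\cL(0,q)=\frac14(\operatorname{tr}q)^2$. With the upward normal we therefore have
\[
2\dW=E(u):=\Delta^2u+\dv J(u),\qquad J(u)=J_1(\nabla u)[\nabla^3u]+J_2(\nabla u)[\nabla^2u,\nabla^2u],
\]
where $J_1(p)=O(|p|^2)$ and $J_2(p)=O(|p|)$ are smooth. If $u$ is even, that is $u(-x)=u(x)$, then $J(u)$ is odd. Put $\Lambda u=u-x\cdot\nabla u$. For the fields in \eqref{eq:Noether}, $\langle Z,\nu\rangle d\sigma$ equals
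\begin{equation}\label{eq:char}
dx,\qquad\Lambda u\,dx,\qquad(|x|^2+u^2-2u\Lambda u)\,dx .
\end{equation}

Fix $0<\lambda\le\frac12$ and let $\rho=(\lambda^2+|x|^2)^{1/2}$. In this subsection $r$ and $s$ range over the powers of $2$ which are at least $\lambda$, and $r_*$ is the smallest of them. Put $U_{r_*}=D_{r_*}$, and $U_r=D_r\setminus D_{r/2}$ for $r>r_*$. Define
\[
[u]_r=\sum_{j=1}^3r^{j-2}\|\nabla^ju\|_{L^2(U_r)},\qquad\{Z\}_r=r\|Z\|_{L^2(U_r)} .
\]
Sobolev's inequality gives $\|\nabla u\|_{L^\infty(U_r)}+r^{1/2}\|\nabla^2u\|_{L^4(U_r)}\le C[u]_r$. Hence, if $[u]_r,[v]_r\le1$,
\begin{equation}\label{eq:cubic}
\{J(u)-J(v)\}_r\le C([u]_r+[v]_r)^2[u-v]_r .
\end{equation}

\begin{lemma}\label{lem:K}
To each odd vector field $Z$ with $\sum_s\{Z\}_s/s<\infty$ one can assign linearly an even function $\cK Z\in W^{3,2}_{\rm loc}(\R^2)$ such that $\cK Z(0)=0$, $\Delta^2\cK Z=\dv Z$, and
\[
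[\cK Z]_r\le C\sum_s\min\Big\{\frac rs,\frac sr\Big\}\{Z\}_s .
\]
\end{lemma}

\begin{proof}
By summation it suffices to treat $Z$ supported in $U_s$. Let $\Gamma=\frac1{8\pi}|x|^2\log|x|$, and let $v$ be $\sum_i\partial_i\Gamma*Z^i$ minus its value at $0$.

Plancherel's theorem gives $\|\nabla^3v\|_{L^2}\le C\|Z\|_{L^2}$. From $|\nabla^3\Gamma|\le C/|x|$ we get $\|\nabla^2v\|_{L^2(D_{8s})}\le C\{Z\}_s$. Since $\nabla v$ is odd, Poincar\'e's inequality bounds it too. This covers $s/4<r\le8s$.

If $r\le s/4$, then $v$ is biharmonic on $D_{s/2}$ and $\nabla v(0)=0$, so interior estimates give the factor $r/s$. If $r>8s$, then $\int Z=0$ gives $|\nabla^jv|\le C|x|^{-j}s\{Z\}_s$ on $U_r$ for $j\ge1$, which is the factor $s/r$.
\end{proof}

\begin{proposition}\label{prop:planar}
Given $C_0$, there are $\kappa_0,C>0$ with the following property. Let $0<\kappa\le\kappa_0$ and $0\le w\le\kappa^2$. Let $u\in C^\infty(\overline D)$ be even with $u(0)=0$, and put $F=E(u)$. Assume that
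\begin{gather}
[u]_r\le C_0\kappa\ \text{ for }r\le1,\qquad|\nabla(u-\kappa P)|\le C_0\kappa^2,\label{eq:hyp1}\\
\|\rho^4F\|_{L^2(D)}+\Big|\int_DF\Big|+\Big|\int_DF\Lambda u\Big|\le C_0\lambda^2w.\label{eq:hyp2}
\end{gather}
Extend $F$ by a constant on $U_2$ and by zero outside $D_2$, so that $\int F=0$. Then $E(v)=F$ has a solution on $\R^2$ with $v(0)=0$ and $[v]_r\le Cw(\lambda/r)^{1/2}$, and
\begin{equation}\label{eq:planar}
|u-v-\kappa P|\le C\kappa^2\rho^2\ \text{ on }D,\qquad\Big|\int_DFP\Big|\le C\Big(\kappa+\frac\lambda\kappa\Big)\lambda w .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: construction of $v$.} We have $F=\sum_sF_s$, where
\[
F_s=F1_{U_s}-\frac{1_{U_{r_*}}}{|U_{r_*}|}\int_{U_s}F .
\]
Each $F_s$ is even, has mean zero, is supported in $D_s$, and satisfies $\|F_s\|_{L^2}\le C\lambda ws^{-3}$. Solve the Neumann problem with datum $F_s$ on $D_s$, extend the gradient of the solution by zero, and sum over $s$. This gives an odd field $Z$ with $\dv Z=F$ and $\{Z\}_r\le Cw\lambda/r$.

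Consider even functions vanishing at $0$, with the norm $\sup_r(r/\lambda)^{1/2}[v]_r$. By Lemma \ref{lem:K} and \eqref{eq:cubic}, the map $v\mapsto\cK(Z-J(v))$ is a contraction of a ball of radius $Cw$. Its fixed point is $v$. In particular
\begin{equation}\label{eq:v}
|v|+\rho|\nabla v|\le Cw(\lambda\rho)^{1/2}.
\end{equation}

\emph{Step 2: the dilation law for $v$.} Since $\cL$ is quadratic in $q$,
\[
\cL_p\cdot\nabla\Lambda v+\cL_q:\nabla^2\Lambda v=-\dv(x\cL).
\]
Test $E(v)=F$ with $\Lambda v\in W^{2,2}_{\rm loc}$ multiplied by a cutoff at radius $R$. Only terms with derivatives of the cutoff remain on the left, and they are $O(w^2\lambda/R)$. Hence $\int_{\R^2}F\Lambda v=0$. On $U_2$ we have $|F|\le C\lambda^2w$. For $\phi=u-v$, \eqref{eq:hyp2} now gives
\begin{equation}\label{eq:dil}
\Big|\int_DF\Lambda\phi\Big|\le C\lambda^2w .
\end{equation}

\emph{Step 3: the difference.} Let $Z'=1_D(J(u)-J(v))$. Then $\phi_0=\phi+\cK Z'$ is even and biharmonic on $D$, and $[\cK Z']_r\le C\kappa^3$. So $[\phi_0]_1\le C\kappa$, and $|\nabla(\phi_0-\kappa P)|\le C\kappa^2$ on $D$. Interior estimates and evenness improve this to
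\[
|\nabla(\phi_0-\kappa P)|\le C\kappa^2|x|,\qquad[\phi_0]_r\le C\kappa r\quad(r\le1).
\]
By Lemma \ref{lem:K} and \eqref{eq:cubic},
\[
[\cK Z']_r\le C\sum_{s\le1}\min\Big\{\frac rs,\frac sr\Big\}\big([\phi]_s+[v]_s\big)^2[\phi]_s .
\]
Put $N_\theta=\max_{r\le1}r^{-\theta}[\phi]_r$. The last estimate gives $N_{1/2}\le C\kappa+C\kappa^2N_{1/2}$, so $N_{1/2}\le C\kappa$. Consequently $\sum_{s\le1}([\phi]_s+[v]_s)^2\le C\kappa^2$. The same estimate then gives $[\cK Z']_r\le C\kappa^2N_1r$. Hence $N_1\le C\kappa$, and
\[
|\nabla(\phi-\kappa P)|\le C\kappa^2\rho .
\]
This proves the first part of \eqref{eq:planar}, and shows that $\Lambda\phi=-\kappa P+O(\kappa^2\rho^2)$. The second part follows from \eqref{eq:dil} and
\begin{equation}\label{eq:Frho}
\int_D\rho^2|F|\le\|\rho^4F\|_{L^2(D)}\|\rho^{-2}\|_{L^2}\le C\lambda w .\qedhere
\end{equation}
\end{proof}

\subsection{Closed Surfaces}

\begin{proof}[Proof of Theorem \ref{thm:static}]
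Let $S_k$ be admissible with $\mathfrak d(S_k)\to0$ and $w_k\to0$, represented as in Lemma \ref{lem:improve}. Fix a small $\kappa>0$. It suffices to prove both inequalities for large $k$ with $C\kappa$ in place of $\eta$, where $C$ does not depend on $\kappa$.

We drop the index $k$ and dilate $\hat S$ by $1/\kappa$, changing $h=h_{a,b,z}$ accordingly. The identity \eqref{eq:weight} and the bound $a\le C\dist(ze_3,\hat S)$ are unaffected. In $B_{100}(0)$ the limit surface is now the graph of $\kappa P+O(\kappa^3)$.

\emph{Step 1: $\hat S$ is a graph near the origin.} For $X\in\hat S$, \eqref{eq:weight} gives $d^2\|\dW\|_{L^2(B_{d/2}(X))}\le Cw$, where $d=d(X)$. Fix $r\le20$. For large $k$, Theorem \ref{thm:KS}(i) and \eqref{eq:noconc} yield
\begin{equation}\label{eq:dA}
d\,|A|\le C\kappa r\qquad\text{on }\hat S\cap B_r(0).
\end{equation}
So $\hat S$ converges in $C^1_{\rm loc}(B_{20}(0)\setminus\{0\})$. The multiplicity is one because the measures converge. Thus $\hat S$ is the graph of an even function $u$ over $\{1\le|x|\le3\}$.

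Continue this graph inwards as long as $|\nabla u|\le1$. On it $d\ge|x|$, so $|x||\nabla^2u|\le C\kappa$. Since $\nabla u$ is odd, integration along a half circle gives
\[
2|\nabla u(x)|\le\pi|x|\sup_{|y|=|x|}|\nabla^2u(y)|\le C\kappa .
\]
The continuation therefore reaches the origin, where $u$ is smooth because $\hat S$ is. As $\hat S$ is connected, it has no other component in $D_3\times(-1,1)$. The same argument with $r=\kappa$ in \eqref{eq:dA} gives $|\nabla u|\le C\kappa^2$ on $D_{\kappa/4}$. Together with the $C^1$ convergence elsewhere, this shows $|\nabla(u-\kappa P)|\le C\kappa^2$ on $D$.

Translate so that $u(0)=0$. By Hausdorff convergence, the exterior of $\hat S$ lies above the graph. Hence
\[
\lambda:=z>0 .
\]
We have $\lambda\to0$ and $a\le C\lambda$. Moreover $d=(1+O(\kappa))\rho$ at all points between the graph and the plane $\{x_3=0\}$.

\emph{Step 2: the hypotheses of Proposition \ref{prop:planar}.} On $D_2$ we know that $|\nabla u|+\rho|\nabla^2u|\le C\kappa$ and $\|\rho^4F\|_{L^2}\le C\lambda^2w$, where $F=E(u)$. Rescale $U_r$ to unit size and test the equation with $\zeta^2\Delta u$, where $\zeta$ is a cutoff. The terms coming from $J(u)$ can be absorbed, because $|J(u)|\le C\kappa^2|\nabla^3u|+C\kappa^3$. This gives $[u]_r\le C(\kappa+w)$, so \eqref{eq:hyp1} holds.

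Let $S'$ be the part of $\hat S$ outside the graph over $D$. There $d\ge\frac12$, so \eqref{eq:weight} and quadratic area growth give
\begin{equation}\label{eq:far}
\int_{S'}d^2|\dW|\,d\sigma\le a^2w\,\|d^{-2}\|_{L^2(S')}\le C\lambda^2w .
\end{equation}
The first two laws in \eqref{eq:Noether}, written as in \eqref{eq:char}, now give \eqref{eq:hyp2}. The third law and \eqref{eq:Frho} give $\big|\int_DF|x|^2\big|\le C(\kappa^2+\lambda)\lambda w$. With \eqref{eq:planar} we obtain, for large $k$,
\begin{equation}\label{eq:FQ}
\Big|\int_DFQ\Big|\le C\kappa\lambda w .
\end{equation}

\emph{Step 3: the position of the sphere.} The set $h(\{x_3<0\})$ is the ball whose diameter is the segment from $be_3$ to $(b+a/\lambda)e_3$. The Jacobian of $h$ is $a^3d^{-6}$. By \eqref{eq:planar} and \eqref{eq:v}, the symmetric difference of this ball and $\Omega$ has volume at most
\[
C\lambda^3\Big(1+\int_D|u|\rho^{-6}\Big)\le C(\lambda+w).
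\]
Since $|\Omega\triangle B|\to0$, we conclude that $b\to-1$ and $a/\lambda\to2$.

Put $y=x/\lambda$ and $\pi_0(y)=-e_3+2(y,1)/(1+|y|^2)$. The map $h$ preserves $\vartheta$. So between the graph and the plane we have $f\circ h=f(\pi_0(y))+O(\kappa)$, for each $f$ under consideration.

\emph{Step 4: conclusion.} Let $\tilde f=\frac12(1+|y|^2)f\circ\pi_0$. By Theorem \ref{thm:conf}, \eqref{eq:Frho} and \eqref{eq:far},
\begin{equation}\label{eq:pair}
\int_Sf\,\dW\,d\sigma=\int_{\hat S}(f\circ h)\frac{d^2}a\,\dW\,d\sigma=\frac\lambda2\int_D\tilde f(x/\lambda)F\,dx+O(\kappa w).
\end{equation}
As $\tilde\Theta=Q$, \eqref{eq:FQ} proves \eqref{eq:staticA}.

Now let $Y=Y_l$. Its integral over any ball centred on the axis vanishes. Comparing $\Omega$ with the ball of Step 3, we find
\[
m_Y(S)=8\lambda^3\int_D\big(Y(\pi_0(x/\lambda))+O(\kappa)\big)\,u\,\rho^{-6}\,dx+O(\lambda^3).
\]
Insert $u=v+\kappa P+O(\kappa^2\rho^2)$. The error terms add up to $O(\kappa^2\lambda+\kappa w)$. Since $\Theta\circ\pi_0=2Q/(1+|y|^2)$, the term $\kappa P$ contributes $\kappa\lambda(\alpha_l+o(1))$.

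To treat $v$, we linearize the transformation law of $\dW$ at the plane and get
\[
\Delta^2\tilde Y=16\mu_l(1+|y|^2)^{-3}\,Y\circ\pi_0 .
\]
The function $\tilde Y$ is rational, with $|\nabla^j\tilde Y|\le C_j(1+|y|)^{-j}$. So we may extend the integral to $\R^2$, at a cost $O(\lambda^3w)$, and integrate by parts. The term $v$ contributes
\[
\frac\lambda{2\mu_l}\int_{\R^2}\tilde Y(x/\lambda)\big(F-\dv J(v)\big)=\frac\lambda{2\mu_l}\int_D\tilde Y(x/\lambda)F\,dx+O(\lambda^3w+w^3).
\]
With \eqref{eq:pair} we arrive at
\[
\mu_lm_Y(S)-\int_SY\dW\,d\sigma\ge\mu_l\kappa\lambda(\alpha_l-C\kappa)-C\kappa w .
\]
Since $\lambda>0$ and $\alpha_l>0$, this proves \eqref{eq:staticB}.
\end{proof}

\section{Collapse of Handles}

We first define the initial surfaces. For small $\varepsilon>0$ let $\lambda=\varepsilon^2$. Let $\zeta$ be a fixed radial cutoff, equal to $1$ near $0$ and supported where $M$ is the graph of $u_M$. Let $\hat S_\varepsilon$ be obtained from $M$ by replacing $u_M$ with
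\[
u_M(x)-\varepsilon\lambda\,\zeta(x)\,\tilde Y_2(x/\lambda),
\]
where $\tilde Y_2$ is, as above, a positive multiple of $Q/(1+|y|^2)$. Set $S_\varepsilon=h_{2\lambda,-1,\lambda}(\hat S_\varepsilon)$.

The perturbation is $O(\varepsilon)$ in $C^1\cap W^{2,2}$, and $M$ is critical. So $\hat S_\varepsilon\in\cN$, and the expansion in Lemma \ref{lem:coercive} gives
\begin{equation}\label{eq:initW}
\W(S_\varepsilon)\le\omega_g+C\varepsilon^2 .
\end{equation}
Outside any fixed ball around $-e_3$, the surface $S_\varepsilon$ is the radial graph over $S^2$ of $-\varepsilon Y_2+O(\varepsilon^2)$, in every $C^m$ norm. By quadratic area growth, its area measure converges to that of $S^2$. Thus $S_\varepsilon$ is admissible and $\mathfrak d(S_\varepsilon)\to0$. The change of variables of Step 4 above gives
\begin{equation}\label{eq:initm}
m_f(S_\varepsilon)=-\varepsilon\langle f,Y_2\rangle_{L^2(S^2)}+O(\varepsilon^2).
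\end{equation}
Let $S_\varepsilon(t)$, $0\le t<T_\varepsilon$, be the maximal smooth Willmore flow starting from $S_\varepsilon$.

\begin{proposition}\label{prop:collapse}
$T_\varepsilon\to0$ as $\varepsilon\to0$. For small $\varepsilon$, all the surfaces $S_\varepsilon(t)$ are admissible.
\end{proposition}

\begin{proof}
Fix a small $T>0$. By \eqref{eq:transport} and $\int w^2\le8\pi$, the area and $|\Omega\triangle B|$ change by at most $C\sqrt T$ up to time $T$. So Proposition \ref{prop:trap} applies for $t\le T$, as long as the flow exists. Lemma \ref{lem:N}(i) and \eqref{eq:initW} then give the much better bound
\begin{equation}\label{eq:diss}
\int_0^{\min\{T,T_\varepsilon\}}w^2\,dt\le C\varepsilon^2 .
\end{equation}
Hence, uniformly on this time interval, $\mathfrak d\to0$ and $\sigma_t$ converges to the area measure of $S^2$.

Suppose that $T_\varepsilon>T$ along a sequence $\varepsilon\to0$, and write $m_f(t)=m_f(S_\varepsilon(t))$. For fixed $\delta$, the times at which $w>\delta$ contribute $O(\varepsilon^2)$ to $\int(1+w)\,dt$. At the other times Theorem \ref{thm:static} applies, with $\eta$ as small as we like. Since $m_f'=-\int f\dW$ and $\int_0^Tw\le C\varepsilon$, integration gives
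\[
m_\Theta(T)=m_\Theta(0)+o(\varepsilon),\qquad m_{Y_l}(T)\ge e^{-\mu_lT}m_{Y_l}(0)-o(\varepsilon)\quad\text{if }\alpha_l>0 .
\]
Let $f_N=\sum_{l\le N}\alpha_lY_l-\Theta$. By \eqref{eq:initm}, these relations imply
\[
m_{f_N}(T)-m_{f_N}(0)\ge\alpha_2(1-e^{-\mu_2T})\,\varepsilon-o(\varepsilon).
\]
On the other hand, $f_N$ is bounded and is continuous off the axis. By \eqref{eq:diss} and the convergence of $\sigma_t$, the left side is at most $C\varepsilon\|f_N\|_{L^2(S^2)}+o(\varepsilon)$, with $C$ independent of $N$. For large $N$ this is a contradiction.
\end{proof}

Next we describe the surface at the singular time.

\begin{proposition}\label{prop:cap}
Fix a sufficiently small $\varepsilon$, and write $S(t)=S_\varepsilon(t)$ and $T=T_\varepsilon$. There are times $t_j\uparrow T$ and symmetric embedded spheres $\Sigma_j$ such that:
\begin{enumerate}
\item[(i)] $\Sigma_j=S(t_j)$ outside a ball whose radius tends to zero;
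\item[(ii)] $\limsup_j\W(\Sigma_j)+\omega_g-4\pi\le\lim_{t\uparrow T}\W(S(t))$;
\item[(iii)] for some $r>0$, $\int_{\Sigma_j\cap B_r(X)}|A|^2\le\varepsilon_1/4$ for all $j$ and $X$;
\item[(iv)] in a ball around a point $p$ of the axis, the $\Sigma_j$ are graphs converging smoothly to a graph which passes through $p$ and is not umbilic there.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: a flat neck.} Lemma \ref{lem:adm} and Theorem \ref{thm:KS}(ii) give $a(t)^4\le C(T-t)$. Since $w\in L^2(0,T)$, there are $t_j\uparrow T$ with $a_j^2(1+w_j)\to0$. The integrals $\int_{\hat S_j}|A|^2$ are bounded. So we can choose $r_j\to0$ with $a_j^2(1+w_j)/r_j^2\to0$ and
\[
\int_{\hat S_j\cap\{r_j/N\le d\le Nr_j\}}|A|^2\,d\sigma\to0\qquad\text{for every }N.
\]
By \eqref{eq:weight} and Theorem \ref{thm:KS}(i), $r_j|A|\to0$ uniformly on each of these regions.

Hence $(\hat S_j-z_je_3)/r_j$ subconverges in $C^2_{\rm loc}(\R^3\setminus\{0\})$ to a union of planes. By \eqref{eq:ratio} there is at most one plane, and it has multiplicity one. Since $\hat S_j$ is connected and $\dist(z_je_3,\hat S_j)\le Ca_j$, there is exactly one, and it passes through $0$.

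\emph{Step 2: removing the handles.} Keep $\hat S_j\cap\{d\le r_j\}$. On $\{r_j\le d\le2r_j\}$, join it by a radial cutoff to the plane just found, translated to $z_je_3$. Continue with that plane. The image under $h_{a_j,b_j,z_j}$ closes up to a symmetric surface $\Sigma_j$, flat near $b_je_3$. It equals $S(t_j)$ outside $B_{a_j/r_j}(b_je_3)$, which is (i).

By Theorem \ref{thm:conf} and Lemma \ref{lem:N}(i),
\[
\W(\Sigma_j)-4\pi=\int_{\hat S_j\cap\{d\le r_j\}}H^2\,d\sigma+o(1)\le\W(S(t_j))-\omega_g+o(1),
\]
which is (ii). Also $\int_{\Sigma_j}|A^\circ|^2\le\gamma^2+o(1)$. Since $2\pi\chi=\W-\frac12\int|A^\circ|^2$ and $\W\ge4\pi$, the surface $\Sigma_j$ is a sphere. Its area is close to $4\pi$, so Theorem \ref{thm:DM} gives (iii).

\emph{Step 3: the north pole.} By \eqref{eq:spike}, $S(t)$ lies in a small neighbourhood of $S^2$. By \eqref{eq:offpole}, there is therefore $r>0$, independent of $\varepsilon$, such that all points at distance at least $\frac1{10}$ from $\pm e_3$ are $r$-regular at all times. We take $r$ so small that $\int_{B_{2r}(X)}|A|^2\le\varepsilon_1/4$ at $t=0$ for $X\in B_{1}(e_3)$. The energy estimate in Theorem \ref{thm:KS}(iii) and a continuity argument show that the points near $e_3$ remain $r$-regular for $t\le cr^4$, hence up to $T$.

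Consequently $S(t)\cap B_{1/2}(e_3)$ is a radial graph $\varphi(t)$, with all derivatives bounded uniformly in $\varepsilon$ and $t<T$. As $\varphi=0$ also solves the flow equation, $\varphi$ solves a homogeneous linear parabolic equation with uniformly smooth coefficients. Initially $\varphi=-\varepsilon Y_2+O(\varepsilon^2)$, and $\|\varphi(t)\|_{L^2}\le C\varepsilon$ by \eqref{eq:diss}. Local parabolic estimates give $\|\partial_t\varphi\|_{C^2}\le C\varepsilon$ near $e_3$.

The Hessian of $Y_2$ at $e_3$ is trace-free and nonzero, and $T$ is small. So the smooth limit of these graphs is not umbilic at its point $p$ on the axis. The balls in (i) contain all the genus of $S(t_j)$, so they stay away from $p$. This proves (iv).
\end{proof}

\section{Creation of Handles}

We begin with a lower bound for the energy of surfaces whose handles collapse. It will show that handles cannot collapse once the energy has decreased fast enough.

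\begin{lemma}\label{lem:lower}
Given $C_0$, there is $C_1$ such that the following holds for small $\varepsilon$. Let $\Sigma$ be a radial graph over $S^2$ with $C^5$ norm at most $C_0\varepsilon$. Let $S_k$ be admissible surfaces within distance $C_0\varepsilon$ of $\Sigma$, with $a_k\to0$. Then
\[
\liminf_{k\to\infty}\Big(\W(S_k)+C_1\varepsilon\int_{S_k}\dist(\cdot,\Sigma)\,d\sigma\Big)\ge\W(\Sigma)+\omega_g-4\pi .
\]
\end{lemma}

\begin{proof}
By \cite{Al} we may assume that $S_k$ converges to an integral varifold $V$ with $\vec H\in L^2$, and that $b_k\to b$.

\emph{Step 1: the density $\theta$ of $V$ at $be_3$ is at most $1$.} Put $\tilde X=X-b_ke_3$ and fix $r<R$. The measure $|\tilde X|^{-2}d\sigma$ is invariant under inversion. So \eqref{eq:ratio} gives, for large $k$,
\[
\int_{S_k\cap\{r<|\tilde X|<R\}}|\tilde X|^{-2}\,d\sigma\le(1+C\gamma)\big(2\pi\log(R/r)+\pi\big).
\]
Letting $k\to\infty$ and then $r\to0$, we get $\theta\le1+C\gamma<1+\gamma_0$. Hence $\theta\le1$.

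\emph{Step 2: $\liminf\W(S_k)\ge\W(V)+\omega_g-4\pi$.} Let $\psi=\psi(|\tilde X|)$ increase from $0$ to $1$ on $[r,2r]$. Apply Lemma \ref{lem:N}(i) to $\hat S_k$ and the ball of radius $\sqrt{a_k}$ around $z_ke_3$. Then use Theorem \ref{thm:conf} and the first variation formula for $\psi\tilde X/|\tilde X|^2$. We obtain
\[
\W(S_k)-\omega_g+o(1)\ge\int_{S_k}\psi\Big|\vec H+\frac{2\tilde X^\perp}{|\tilde X|^2}\Big|^2\ge\int_{S_k}\psi H^2-2\int_{S_k}\frac{\psi'}{|\tilde X|} .
\]
Let $k\to\infty$ and then $r\to0$, rescaling $\psi$. The last term tends to $-4\pi\theta\ge-4\pi$, and the claim follows by lower semicontinuity.

\emph{Step 3: $\W(V)\ge\W(\Sigma)-C_1\varepsilon\int\dist(\cdot,\Sigma)\,dV$.} In this step $d$ is the signed distance to $\Sigma$, and $\nabla^\top$ is the gradient along $V$. Let $H_0$ be the mean curvature of $\Sigma$, extended constantly along normals, and let $Z=H_0\nabla d$. Then $\Delta d+2H_0=O(|d|)$, and $H_0=-1+O(\varepsilon)$ in $C^2$. For a unit normal $\nu$ of $V$ we have $D^2d(\nu,\nu)=O(|\nabla^\top d|^2)$.

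The first variation formula for $Z$ gives
\[
\W(V)=\int\Big(|\vec H-Z|^2+\Phi-\nabla^\top H_0\cdot\nabla^\top d+O(|\nabla^\top d|^2)\Big)dV,\qquad\Phi=-H_0\Delta d-H_0^2 .
\]
The same formula for $d\nabla d$ and for $d\nabla H_0$ gives
\begin{align*}
\int|\nabla^\top d|^2\,dV&\le C\int\big(d^2+|d||\vec H-Z|\big)\,dV,\\
\Big|\int\nabla^\top H_0\cdot\nabla^\top d\,dV\Big|&\le C\varepsilon\int|d|\big(1+|\vec H-Z|\big)\,dV .
\end{align*}
Let $\Phi_0\ge0$ be defined by $\dv(\Phi_0\nabla d)=0$ and $\Phi_0=H_0^2$ on $\Sigma$. Then $\Phi=\Phi_0$ on $\Sigma$. For $\Sigma=S^2$ one computes $\Phi-\Phi_0=-(1-1/|X|)^2$. In general, therefore, $|\Phi-\Phi_0|\le C(\varepsilon+|d|)|d|$.

Each $S_k$ is homologous to $\Sigma$ in a tubular neighbourhood, because $|\Omega_k\triangle B|\le1$. Hence
\[
\int_{S_k}\Phi_0\,d\sigma\ge\int_{S_k}\Phi_0\langle\nabla d,\nu\rangle\,d\sigma=\W(\Sigma),
\]
and so $\int\Phi_0\,dV\ge\W(\Sigma)$. Young's inequality and $|d|\le C_0\varepsilon$ finish the proof.
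\end{proof}

\begin{proposition}\label{prop:birth}
Let $\Sigma_j$ be symmetric surfaces of a fixed genus $g_0$, with bounded area and energy, which satisfy (iii) and (iv) of Proposition \ref{prop:cap}. Along a subsequence there are surfaces $S_j$ of genus $g_0+g$, equal to $\Sigma_j$ outside balls shrinking to $p$, with
\[
\W(S_j)\le\W(\Sigma_j)+\omega_g-4\pi .
\]
Their flows exist on a common interval $[0,t_0]$ and converge smoothly on $(0,t_0]$ to a Willmore flow $S(t)$ of closed immersed surfaces of genus $g_0+g$. On any open subset of $\R^3\setminus\{p\}$ where the $\Sigma_j$ converge smoothly, $S(t)$ converges smoothly to the same limit as $t\downarrow0$.
\end{proposition}

\begin{proof}
Translate the graphs in (iv) so that they pass through $p=0$. Exchange $x_1$ and $x_2$ if necessary, and dilate by a large factor. Then $\Sigma_j\cap B_{10}(0)$ is the graph of
\[
f_j=\varepsilon(s_jQ+s_j'|x|^2)+O(\varepsilon^3|x|^4),\qquad s_j\to-1,
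\]
with corresponding bounds on the derivatives, and $f_j\to f$ smoothly. The number $\varepsilon$ is as small as we like and is fixed in Step 3. The constants $c$ and $C$ do not depend on $\varepsilon$ or $j$, whereas $t_0$ may depend on $\varepsilon$.

Fix a radial cutoff $\chi$ with $\chi=1$ on $D_2$ and support in $D_3$. Since $\Delta(\chi Q)=(r^2\chi''+5r\chi')\cos2\vartheta$ and $\Delta\cos2\vartheta=-4r^{-2}\cos2\vartheta$, where $r=|x|$, we have
\begin{equation}\label{eq:16pi}
\int\cos2\vartheta\;\Delta^2(\chi Q)\,dx=\int\Delta(\cos2\vartheta)\,\Delta(\chi Q)\,dx=16\pi .
\end{equation}

\emph{Step 1: the connected sum of \cite{BK}.} Let $\lambda=\lambda_j\to0$. The complete surface $h_{\lambda,\lambda\beta,0}(M\setminus\{0\})$ has energy $\omega_g-4\pi$. Outside $B_{C\lambda}(0)$ it is the graph of
\[
u_\lambda=-\lambda\cos2\vartheta+O(\lambda^3|x|^{-2}),
\]
with corresponding bounds on the derivatives. Put $r_1=\lambda^{2/3}$ and $r_2=\lambda^{1/3}$. We obtain $S_j$ by joining the part $|x|\le r_1$ of this surface to $\Sigma_j$ through the graph of
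\[
u_1+u_2,\qquad u_1=\big(1-\chi(x/r_1)\big)f_j,\qquad u_2=\chi(x/r_2)\,u_\lambda,\qquad r_1\le|x|\le3r_2 .
\]

On this annulus $|\nabla u_i|+\|\nabla^2u_i\|_{L^2}\le C\lambda^{1/3}$. So replacing $\cL$ by $\frac14(\Delta u)^2$ costs $O(\lambda^{4/3})$. The cutoffs change the separate energies of $f_j$ and $u_\lambda$ by $O(r_1^2+\lambda^2/r_2^2)=O(\lambda^{4/3})$. By \eqref{eq:16pi}, the cross term is $\frac12\int\Delta u_1\Delta u_2=8\pi s_j\varepsilon\lambda+O(\lambda^{5/3})$. Therefore
\begin{equation}\label{eq:BK}
\W(S_j)=\W(\Sigma_j)+\omega_g-4\pi-(8\pi+o(1))\,\varepsilon\lambda_j .
\end{equation}

\emph{Step 2: localization.} Let $\Pi=h_{2,1,-1}$. It maps the upper half space onto $B$, and $0$ to $-e_3$. Suppose that an immersed surface $S$ is the graph of a small function $u$ in $B_8(0)\setminus B_{2/5}(0)$. Keep the part inside, replace $u$ by $\chi u$, continue with the plane $\{x_3=0\}$, and apply $\Pi$. This gives a closed surface, which we call $S^\sharp$.

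The surfaces $\Sigma_j^\sharp$ are radial graphs of size $O(\varepsilon)$ in $C^5$, and converge smoothly to some $\Sigma^\sharp$. The identity \eqref{eq:BK} also holds for $S_j^\sharp$ and $\Sigma_j^\sharp$. In particular $\mathfrak d(S_j^\sharp)\le C\varepsilon$. Also $\int_{S_j^\sharp}\dist(\cdot,\Sigma_j^\sharp)=O(\lambda^{5/3})$.

The surface $S_j^\sharp$ is admissible. To see this, pull it back by $\Pi\circ h_{\lambda,\lambda\beta,0}$, whose pole is at $z=\lambda/(1+\lambda\beta)>0$. The result equals $M$ outside $B_{C\lambda^{1/3}}(0)$. Inside, it is the inversion of a graph $u$ over $\{|x|\ge r_1\}$ with
\[
|u|/|x|+|\nabla u|+|x||\nabla^2u|\le C\big(\lambda/|x|+\varepsilon|x|1_{D_3}\big).
\]
Inversion preserves such scale invariant bounds. So this part is a graph through $0$ with slope $O(\varepsilon)$ and $\int|A|^2=O(\varepsilon^2)$, as required.

Let $S_j(t)$, $0\le t<T_j$, be the flow of $S_j$. We claim that for some small $r_0,t_0>0$, independent of $j$,
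\begin{equation}\label{eq:boot}
\text{all points outside }B_{1/4}(0)\text{ are $r_0$-regular for }t<\min\{t_0,T_j\}.
\end{equation}
Assume that this holds up to some time. By Theorem \ref{thm:KS}(iii), the speed outside $B_{1/3}(0)$ is at most $Ct^{-3/4}$, and the flow is uniformly smooth in $B_9(0)\setminus B_{1/3}(0)$ down to $t=0$. For small $t_0$ it is therefore a graph in $B_8(0)\setminus B_{2/5}(0)$, with $C^4$ norm $O(\varepsilon)$. So $S_j^\sharp(t)$ is defined.

On the part that was kept, its normal velocity is $V=-|D\Pi|^4\dW$, with $c\le|D\Pi|\le C$. On the rest, $V$ and $\dW$ are $O(\varepsilon)$. With $w_j(t)=w(S_j^\sharp(t))$ we get
\begin{equation}\label{eq:forced}
\frac d{dt}\W(S_j^\sharp(t))\le-cw_j^2+C\varepsilon^2,\qquad\|V\|_{L^2}\le C(w_j+\varepsilon).
\end{equation}
In particular $S_j^\sharp(t)$ is embedded and $\int\|V\|_{L^2}^2\,dt\le C$. For small $t_0$ and large $j$, \eqref{eq:transport} and \eqref{eq:spike} show that $S_j^\sharp(t)$ has area close to $4\pi$, has $\mathfrak d\le C\varepsilon$, and lies within distance $\varepsilon$ of $\Sigma_j^\sharp$. By Proposition \ref{prop:trap} it is admissible.

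It follows that $S_j(t)\cap B$ lies in $\{|x_3|\le C\varepsilon\}$. Hence \eqref{eq:offpole}, carried back by $\Pi$, gives $\int_{B_{2r_0}(X)}|A|^2\le\varepsilon_1/2$ for $\frac14\le|X|\le\frac12$. For $|X|\ge\frac12$, Theorem \ref{thm:KS}(iii) gives the same bound on $\overline B_{r_0}(X)$, provided $t_0\le cr_0^4$. By continuity, \eqref{eq:boot} follows.

By \eqref{eq:offpole}, \eqref{eq:boot} and Theorem \ref{thm:KS}(iii), the flows are now uniformly smooth down to $t=0$ wherever the $\Sigma_j$ converge smoothly, except near the part of the axis inside $B_{1/4}(0)$. By \eqref{eq:spike}, for small $t$ and large $j$ they come close to that segment only near $0$.

\emph{Step 3: fast dissipation.} Let $C_1$ be given by Lemma \ref{lem:lower}, and put
\[
\mathcal E_j(t)=\W(S_j^\sharp(t))+C_1\varepsilon\int_{S_j^\sharp(t)}\dist(\cdot,\Sigma_j^\sharp)\,d\sigma .
\]
By \eqref{eq:forced} and \eqref{eq:transport}, there is $K$, independent of $\varepsilon$, such that $\mathcal E_j'\le-\varepsilon^2$ at almost every time at which $w_j\ge K\varepsilon$. Take $\delta$ from Theorem \ref{thm:static} for $\eta=1/K$. Fix $\varepsilon$ so small that $K\varepsilon\le\delta$ and $\mathfrak d(S_j^\sharp(t))\le\delta$.

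We claim that, after decreasing $t_0$, $w_j(t)\ge K\varepsilon$ for all large $j$ and all $t<\min\{t_0,T_j\}$. Otherwise $w_j(t_j)<K\varepsilon$ along a subsequence with $t_j\to0$. Then \eqref{eq:staticA} gives
\[
\Big|\int_{S_j^\sharp(t_j)}\Theta\,\dW\,d\sigma\Big|\le\varepsilon .
\]
These surfaces converge to $\Sigma^\sharp$ as measures, and smoothly off the axis. Since $w_j(t_j)$ is bounded, the inequality passes to $\Sigma^\sharp$. But on the graph of $\chi f$ over $D_3$ we have $(\Theta\circ\Pi)/|D\Pi|=\cos2\vartheta+O(\varepsilon)$. So Theorem \ref{thm:conf} and \eqref{eq:16pi} give
\[
\Big|\int_{\Sigma^\sharp}\Theta\,\dW\,d\sigma\Big|=\frac12\Big|\int\cos2\vartheta\;\Delta^2(\chi f)\,dx\Big|+O(\varepsilon^2)=8\pi\varepsilon+O(\varepsilon^2).
\]
For small $\varepsilon$ this is a contradiction, which proves the claim.

The gain in \eqref{eq:BK} exceeds the initial distance term, which is $O(\lambda_j^{5/3})$. Therefore
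\begin{equation}\label{eq:drop}
\mathcal E_j(t)\le\W(\Sigma_j^\sharp)+\omega_g-4\pi-\varepsilon^2t\qquad\text{for }t<\min\{t_0,T_j\}.
\end{equation}

\emph{Step 4: conclusion.} Let $a_j(t)$ be the parameter $a$ in a representation of $S_j^\sharp(t)$. By Lemma \ref{lem:adm} and \eqref{eq:boot}, a lower bound on $a_j(t)$ makes all points regular for $S_j(t)$ at a definite scale.

Suppose that $T_j\le t_0$ for some large $j$. Then Theorem \ref{thm:KS}(ii) forces $a_j(t)\to0$ as $t\uparrow T_j$. Since $T_j>0$, Lemma \ref{lem:lower} with $\Sigma=\Sigma_j^\sharp$ contradicts \eqref{eq:drop}. So $T_j>t_0$.

In the same way, for each $t_1>0$, the functions $a_j$ are bounded below on $[t_1,t_0]$ uniformly for large $j$. Otherwise Lemma \ref{lem:lower} with $\Sigma=\Sigma^\sharp$ would contradict \eqref{eq:drop}.

By Theorem \ref{thm:KS}(iii), the curvature and all its derivatives are thus bounded on compact subsets of $(0,t_0]$. The areas are bounded by \eqref{eq:transport}, and hence so are the diameters. After reparametrization, a subsequence converges smoothly to a flow of closed immersed surfaces of the same genus. The last assertion of the proposition follows from the end of Step 2.
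\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:birth}]
Apply Proposition \ref{prop:birth} with $\Sigma_j=\Sigma$. The area measures of $S_j$ converge to that of $\Sigma$. By \eqref{eq:transport}, the functions $t\mapsto\int_{S_j(t)}\zeta\,d\sigma$ are H\"older continuous with exponent $\frac12$, uniformly in $j$. So $S(t)\to\Sigma$ as measures.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $S_0=S_\varepsilon$ and $T=T_\varepsilon$, with $\varepsilon$ small. The energy bound is \eqref{eq:initW}, and (i) is Proposition \ref{prop:collapse}.

By \eqref{eq:transport}, $\sigma_t$ and $1_{\Omega(t)}$ have limits as $t\uparrow T$. Let $\Sigma_j$ be the spheres of Proposition \ref{prop:cap}, and let $S_j$ be the surfaces of genus $g$ which Proposition \ref{prop:birth} associates with them. Both differ from $S(t_j)$ only inside balls of vanishing radius. By quadratic area growth, their area measures and enclosed domains converge to these same limits. By Proposition \ref{prop:cap}(ii), the energies of both sequences are at most $\lim_{t\uparrow T}\W(S(t))+o(1)$, which is less than $8\pi$.

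By Proposition \ref{prop:cap}(iii) and Theorem \ref{thm:KS}, the flows of $\Sigma_j$ exist for a uniform time and subconverge, for positive times, to a smooth flow of spheres. By Proposition \ref{prop:birth}, the flows of $S_j$ subconverge, for positive times, to a smooth flow of surfaces of genus $g$. Both limit flows are embedded, since their energy is below $8\pi$.

Attach either of them to $S(t)$ at time $T$. The uniform H\"older bounds coming from \eqref{eq:transport} give condition (ii) of Definition \ref{def:flow}. The energy bound just stated, together with the energy identity on each side of $T$, gives condition (iii).
\end{proof}

\appendix
\section{Lawson's Surfaces}\label{app}

We prove Proposition \ref{prop:Lawson}. For completeness we derive its stability part, in the form used above, from the index theorem of \textsc{Kapouleas} and \textsc{Wiygul} \cite{KaW}.

In $S^3\subset\mathbb C^2$ let $p_k=(e^{ik\pi/(g+1)},0)$ and $q_l=(0,i^l)$. We use the following known facts about $\xi=\xi_{g,1}$.
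\begin{itemize}
\item It is embedded and minimal of genus $g$. It contains the great circle through $p_k$ and $q_l$ for all $k,l$, and it is invariant under the reflections $(z_1,z_2)\mapsto(z_1,\pm i\bar z_2)$ \cite{La,KaW}.
\item The operator $L=\Delta+|A|^2+2$ has exactly $2g+3$ positive eigenvalues, counted with multiplicity, and its kernel is induced by Killing fields. This is \cite{KaW} for $g\ge2$, and a Fourier computation for $g=1$.
\item The second variation of the Willmore energy is $\frac12\int L\varphi\,(L-2)\varphi$ \cite{We}.
\end{itemize}

\emph{Umbilic points.} In gnomonic coordinates at $q_l$, the surface is the graph of a function that vanishes on $g+1$ lines through the origin, hence to order at least $g+1$. So the Hopf differential vanishes to order at least $g-1$ at each of the four points $q_l$. It has only $4g-4$ zeros, so $p_0$ is not umbilic.

Project stereographically from a point of the circle $\{z_2=0\}$ which is not on $\xi$. We may arrange that this circle becomes the axis, that the two mirrors become coordinate planes, and that $p_0$ goes to $0$. By symmetry, the normal at $0$ is vertical and the graph function there is even in each variable. A reflection in $x_3$, an exchange of $x_1$ and $x_2$, and a dilation give (i).

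\emph{Stability.} The functions $\langle\nu,v\rangle$, $v\in\R^4$, form a four-dimensional space on which $L=2$. They are the normal parts of the non-isometric conformal fields of $S^3$.

Consider $\varphi=\langle\nu,p_0\rangle$. In the coordinates above it is a positive multiple of a first derivative of the graph function, so it vanishes to order at least $g$ at each $q_l$. It vanishes to order at least $2$ at $\pm p_0$, because $\nabla\varphi=-A(p_0^\top)$. The nodal set of $\varphi$ is a finite graph, in which $2k$ edges meet at a zero of order $k$ \cite{Ch}. So the Euler characteristics of the nodal domains add up to at least
\[
(2-2g)+4(g-1)+2=2g .
\]
There are therefore at least $2g$ nodal domains. By Courant's theorem, at least $2g-1$ eigenvalues of $L$ exceed $2$.

This accounts for all $2g+3$ positive eigenvalues. Hence none lies in $(0,2)$, and $2$ has multiplicity exactly four. Thus $L(L-2)\ge0$, and its kernel is induced by conformal Killing fields. By M\"obius invariance this is (ii).\qed

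{\small
\noindent\textbf{Keywords} Willmore flow, non-uniqueness, reverse bubbling, finite-time singularities, conservation laws, Lawson surfaces.
}

\end{document}
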